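\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1.}}

\begin{document}
\title{A local limit theorem for random walks on\\ Lie groups of polynomial volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
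\maketitle

\begin{abstract}
We prove a local limit theorem on every connected Lie group of polynomial volume growth. The step distribution is only assumed to be aperiodic, centered and of finite variance. In particular, it may be finitely supported. For measures without a density, the theorem was known for nilpotent groups and for Euclidean motion groups, under moment conditions whose order grows with the dimension. We realize the group harmonically in its nilshadow and identify the limit as the heat kernel of a sub-Laplacian with a drift in the second layer. The passage from the central to the local limit theorem rests on a Poincar\'e inequality for singular measures, which requires neither a spectral gap nor a Diophantine condition. We also obtain a two-sided concentration bound and compute the limit in two examples.

\vspace{3mm}
\noindent{\bf AMS Classification (2020):} 60B15, 60F05, 60G50, 22E25, 22E30
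\end{abstract}

\section{Introduction}

A local limit theorem (LLT) gives the asymptotic probability that a random walk lies, after $n$ steps, in a set of fixed size. On $\R^m$, Stone \cite{Stone} proved it for all non-lattice distributions of finite variance. On compact groups it is the equidistribution theorem of Kawada and It\^o \cite{KI}. Both are examples of groups of {\it polynomial volume growth}, where centered random walks are diffusive. It is therefore natural to ask whether Stone's theorem holds on every connected Lie group of this class. We refer to Breuillard \cite{Bre} for the history of the local limit problem on Lie groups.

When the step distribution has a compactly supported continuous density, the answer was given by Alexopoulos \cite{A1}. Singular distributions are harder. A finitely supported walk never leaves a countable subgroup, which may be free, and convolution brings no smoothing. B\'enard and Frisch \cite{BF} have recently shown that, without moment conditions, singular walks on nilpotent Lie groups may even have non-constant bounded harmonic functions.

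As far as we know, LLTs for singular measures on non-abelian, non-compact groups of polynomial growth concern two families. The first consists of the Euclidean motion groups. After the work of Kazhdan \cite{Kaz} and Guivarc'h \cite{Gui2} in the plane, Varj\'u \cite{Var} proved an LLT for random isometries of $\R^m$ having a moment of order greater than $m^2+3m$. See Lindenstrauss--Varj\'u \cite{LV} for finer results under a spectral gap hypothesis. The second family consists of the nilpotent groups, studied by Breuillard \cite{Bre2}, Diaconis--Hough \cite{DH}, Hough \cite{Hough} and B\'enard--Breuillard \cite{BB}. In the centered case, \cite{BB} requires a moment of order greater than $D+2$, where $D$ is the degree of growth. These proofs use Fourier analysis adapted to the family in question.

In this paper we answer the question for all connected Lie groups of polynomial growth (Theorem \ref{LLT}). We assume only a second moment, which is a new result for the two families above as well.

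Our starting point is the method of Ishiwata, Kawabi and Namba \cite{IKN} for nilpotent covering graphs. They realize the graph in a nilpotent Lie group so that the first layer of the walk is a martingale. Averaging over the finite quotient graph then produces the Albanese metric on the first layer and a drift in the second, and the higher layers do not enter the generator. A Lie group of polynomial growth has a similar structure, with a compact group of rotations in place of the finite graph. The same method gives a semigroup central limit theorem (CLT) and identifies the constant in the LLT. CLTs on such groups go back to Raugi \cite{Raugi}, and we claim no novelty for this step.

The main work is to descend from the scale $\sqrt n$ to the scale $1$. On discrete groups this can be done with Nash and pseudo-Poincar\'e inequalities, as in Coulhon--Saloff-Coste \cite{CS} and Hebisch--Saloff-Coste \cite{HS}. For a singular measure these inequalities fail. If the starting point is smoothed, the law of the walk is regular under left translations, whereas the energy controls only certain right translations. The two are related by conjugations of polynomial size. We transfer the regularity from one side to the other along the lower central series. On its stable term we use a variant of the Solovay--Kitaev commutator construction (see \cite{DN}), which has been used for compact groups by Dolgopyat \cite{Dol} and Varj\'u. On the remaining terms we argue one layer at a time, as is done by other means in \cite{Hough,BB}.

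Section 2 contains the framework and the statements. In Section 3 we collect geometric facts, prove the CLT, and introduce the energy and an auxiliary covering group. The main results are proved in Section 4, and Section 5 gives examples. The letter $C$ stands for positive constants whose value may vary. A subscript indicates a dependence that matters.

\section{Framework and Results}

Let $G$ be a non-compact connected Lie group of dimension $d$, with Lie algebra $\g$ and a left invariant Riemannian metric. We write $|g|$ for the distance from the unit to $g$ and put $B(r)=\{|g|\le r\}$. We assume that $G$ has polynomial volume growth. By Guivarc'h \cite{Gui} and Jenkins \cite{Jen}, this holds if and only if every $\mathrm{ad}\,X$, $X\in\g$, has purely imaginary spectrum. In that case $G$ is unimodular, and the volume of $B(r)$ is comparable to $r^D$ for $r\ge1$, where $D\geq 1$ is an integer.

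Let $\mu$ be a Borel probability measure on $G$ with support $S$. Let $g_1,g_2,\dots$ be independent with law $\mu$. The random walk $\xi_n=g_1\cdots g_n$ has law $\mu^n$. We consider three conditions.
\begin{itemize}
\item[{\bf (A)}] $S$ generates a dense subgroup of $G$ and is not contained in a coset of a proper closed normal subgroup.
\item[{\bf (M)}] $\int|g|^2\,\mu(dg)<\infty$.
\item[{\bf (C)}] $\int\chi\,d\mu=0$ for every continuous homomorphism $\chi:G\to\R$.
\end{itemize}

We now describe the space in which $G$ is realized. Apply Losert's embedding theorem \cite{Los} to the quotient of $G$ by its maximal compact normal subgroup. It gives a simply connected nilpotent Lie group $N$, a compact group $K\subset\mathrm{Aut}(N)$ and a continuous homomorphism
$$
\iota:G\longrightarrow\hG:=N\rtimes K,\qquad \iota(g)=\Phi(g)\kappa(g),
$$
with compact kernel and closed cocompact image. We may assume that $\kappa(G)$ is dense in $K$, so that $K$ is connected. The group $G$ acts properly and cocompactly on $N$ by $g[a]=\Phi(g)\cdot\kappa(g)a$, and
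\begin{equation}\label{cocycle}
\Phi(xy)=\Phi(x)\cdot\kappa(x)\Phi(y)\qquad(x,y\in G).
\end{equation}
We call $\Phi$ a {\it realization}. Conjugating $\iota$ by $o\in N$ leaves $\kappa$ unchanged and gives another realization $g\mapsto o^{-1}\cdot g[o]$.

We identify $N$ with its Lie algebra $\n$ by the exponential map. Let $\n=\n_1\supset\n_2\supset\cdots\supset\n_{J+1}=\{0\}$ be the lower central series. Fix a $K$-invariant inner product, write $\n_j=\n^{(j)}\oplus\n_{j+1}$ orthogonally, and put $d_j=\dim\n^{(j)}$. Then $D=\sum_j jd_j$. For $a=\sum_j a^{(j)}$ and $\ve>0$ we set
$$
\tau_\ve a=\sum_j\ve^ja^{(j)},\qquad \|a\|=\sum_j|a^{(j)}|^{1/j},\qquad \Phi_\ve=\tau_\ve\circ\Phi .
$$
The product $a\cdot_\ve b=\tau_\ve(\tau_{1/\ve}a\cdot\tau_{1/\ve}b)$ is polynomial in $(\ve,a,b)$. Its value at $\ve=0$ is denoted by $a*b$. The {\it limit group} $(N,*)$ is stratified, $K$ acts on it by automorphisms, and Lebesgue measure $da$ is its Haar measure. We write $Z_*$ for the left invariant vector field on $(N,*)$ given by $Z\in\n$. By Lemma \ref{geom} below, the Haar measure of $G$ can be normalized so that
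\begin{equation}\label{haar}
\lim_{\ve\searrow0}\ve^D\int_GQ\big(\Phi_\ve(g)\big)\,dg=\int_NQ(a)\,da\qquad\big(Q\in C_c(N)\big).
\end{equation}

Assume {\bf (A)}, {\bf (M)} and {\bf (C)}. By Lemma \ref{harm} below, we may choose the realization to be {\it harmonic}, that is,
\begin{equation}\label{harmonic}
\int_G\Phi(g)^{(1)}\,\mu(dg)=0 .
\end{equation}
With $dk$ the Haar probability measure of $K$, we put
$$
\Sigma=\int_K\!\int_Gk\Phi(g)^{(1)}\otimes k\Phi(g)^{(1)}\,\mu(dg)\,dk,\qquad
\beta=\int_K\!\int_Gk\Phi(g)^{(2)}\,\mu(dg)\,dk .
$$
These play the roles of the Albanese metric and of the drift in \cite{IKN}. The tensor $\Sigma$ is positive definite (Lemma \ref{harm}), so $\Sigma=\sum_iV_i\otimes V_i$ for a basis $V_1,\dots,V_{d_1}$ of $\n^{(1)}$. The operator
$$
\LL=\frac12\sum_{i=1}^{d_1}V_{i*}^2+\beta_*
$$
generates a Feller semigroup on $C_0(N)$, and $C_c^\infty(N)$ is a core for it (cf.\ \cite[p.~304]{Rob} and \cite[Section 4.1]{IKN}). We define $\HH$ by $e^{\LL}Q(a)=\int Q(b)\HH(a^{-1}*b)\,db$. Since $\beta$ lies in the commutator subalgebra, the two-sided Gaussian estimates of Alexopoulos \cite{A2} apply. Hence $\HH$ is a continuous, strictly positive probability density vanishing at infinity. It is $K$-invariant, because $\Sigma$ and $\beta$ are.

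Our main result is the following.

\begin{tm}\label{LLT}
Assume {\bf (A)}, {\bf (M)} and {\bf (C)}. For every $F\in C_c(G)$,
\begin{equation}\label{main}
\lim_{n\to\infty}\ \sup_{x\in G}\Big|n^{D/2}\,\E\big[F(\xi_nx^{-1})\big]-\HH\big(\Phi_{n^{-1/2}}(x)\big)\int_GF(g)\,dg\Big|=0,
\end{equation}
and the same holds with $F(x^{-1}\xi_n)$ in place of $F(\xi_nx^{-1})$. In particular, $n^{D/2}\mu^n$ converges vaguely to $\HH(0)\,dg$, and $\HH(0)>0$.
\end{tm}

The second result needs no centering. It allows translations on both sides, which is what lets us work with a second moment only.

\begin{tm}\label{upper}
Assume {\bf (A)} and {\bf (M)}. For all $b,c\ge1$ there is $C>0$ such that
$$
\Pb\big(x\xi_ny^{-1}\in B(c)\big)\le Cn^{-D/2}
$$
for all $n\ge1$ and all $x,y\in G$ with $\min\{|x|,|y|\}\le n^b$.
\end{tm}

We add some comments. Condition {\bf (A)} is necessary for any normalization of $\mu^n$ to converge to a Haar measure. Neither {\bf (M)} nor {\bf (C)} can be omitted from the last assertion of Theorem \ref{LLT}, already for $G=\R$. The theorem contains the ratio limit theorem $\mu^n(F_1)/\mu^n(F_2)\to\int F_1/\int F_2$ for $F_1,F_2\in C_c(G)$ with $\int F_2\neq0$. On the other hand, we obtain no rate of convergence, whereas \cite{Var,BB} give error terms under stronger hypotheses. The non-centered walks of \cite{BB} are also outside the scope of Theorem \ref{LLT}.

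\section{Preparations}

Condition {\bf (A)} is in force from now on. Harmonicity and {\bf (C)} are used only in Sections 3.2 and 4.4.

\subsection{Large scale geometry}

We use two standard estimates (cf.\ \cite{Gui}):
\begin{gather}
\|\Ad g\|\le C(1+|g|)^d,\label{Ad}\\
C^{-1}(1+|g|)\le1+\|\Phi(g)\|\le C(1+|g|).\label{QI}
\end{gather}
The first holds because a Levi subgroup is compact and the radical acts by triangular matrices with diagonal entries of modulus one. For the second, let $d_N$ be the left invariant Riemannian distance on $N$ given by our inner product. It is $\hG$-invariant, so $\Phi$ is a quasi-isometry, and $1+d_N(0,a)$ is comparable to $1+\|a\|$. From (\ref{cocycle}) and (\ref{QI}) we get, for $|x|,|y|\le R/\ve$,
\begin{equation}\label{approx}
\begin{aligned}
\Phi_\ve(xy)&=\Phi_\ve(x)*\kappa(x)\Phi_\ve(y)+O_R(\ve),\\
\Phi_\ve(x^{-1}y)&=\kappa(x)^{-1}\big(\Phi_\ve(x)^{-1}*\Phi_\ve(y)\big)+O_R(\ve).
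\end{aligned}
\end{equation}

\begin{lm}\label{geom}{\rm (1)} There is a Haar measure on $G$ satisfying {\rm (\ref{haar})}.

\noindent{\rm (2)} For every $\delta>0$ there are a neighborhood $U$ of the unit and $C_\delta>0$ such that $|x^{-1}ux|\le\delta|x|+C_\delta$ for $u\in U$ and $x\in G$.

\noindent{\rm (3)} There is $C>0$ such that $m_A(A\cap B(2r))\le Cm_A(A\cap B(r))$ for all $r\ge1$ and all closed subgroups $A$, where $m_A$ is a left Haar measure of $A$.
\end{lm}

\begin{proof}
(1) The action on $N$ is proper and cocompact. Hence there is a non-negative $\Theta\in C_c(N)$ with $\int_G\Theta(g^{-1}[a])\,dg=1$ for all $a$. We scale $dg$ so that $\int\Theta=1$. Then
$$
\ve^{-D}\int_NQ\,da=\int_G\int_NQ\big(\tau_\ve(g[b])\big)\Theta(b)\,db\,dg .
$$
Only $g\in B(C/\ve)$ contribute, here and in (\ref{haar}). For such $g$ and for $b\in\mathrm{supp}\,\Theta$ we have $\tau_\ve(g[b])=\Phi_\ve(g)+O(\ve)$. This gives (\ref{haar}).

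(2) Let $|u|\le1$ and $\ve=1/|x|\leq 1$. The point $a=\Phi_\ve(x)$ stays in a fixed compact set, and (\ref{approx}) gives $\Phi_\ve(x^{-1}ux)=\kappa(x)^{-1}(a^{-1}*\kappa(u)a)+O(\ve)$. This is as small as we wish when $u$ is close to the unit and $|x|$ is large. The claim follows from (\ref{QI}).

(3) A maximal $r$-separated subset of $A\cap B(2r)$ has at most $C$ points, by the volume estimate in $G$. The corresponding left translates of $A\cap B(r)$ cover $A\cap B(2r)$.
\end{proof}

\subsection{The harmonic realization and a semigroup CLT}

Let $W_0$ be the space of $K$-fixed vectors in $\n^{(1)}$, and let $W_1$ be its orthogonal complement in $\n^{(1)}$. The $W_0$-component $\chi(g)$ of $\Phi(g)^{(1)}$ defines a homomorphism $\chi:G\to W_0$. It is onto, since its image is connected and cocompact.

We shall use the following observation twice. If $V$ is a finite dimensional orthogonal $K$-module without non-zero fixed vectors, then $I-\int\kappa(g)\,\mu(dg)$ is invertible on $V$. Indeed, by strict convexity a vector in its kernel is fixed by $\kappa(S)$, hence by $K$.

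\begin{lm}\label{harm}
Under {\bf (M)} and {\bf (C)}, there is a harmonic realization, and $\Sigma$ is positive definite.
\end{lm}

\begin{proof}
The vector $v=\int\Phi(g)^{(1)}\mu(dg)$ lies in $W_1$ by {\bf (C)}. Solve $(I-\int\kappa\,d\mu)o=v$ with $o\in W_1$. Then $o^{-1}\cdot g[o]$ satisfies (\ref{harmonic}). If $\Sigma$ were degenerate, its kernel would be a non-zero $K$-invariant subspace orthogonal to $\Phi(S)^{(1)}$. By (\ref{cocycle}) it would be orthogonal to $\Phi(G)^{(1)}$, contrary to cocompactness.
\end{proof}

\begin{pr}\label{CLT}
Assume {\bf (M)} and {\bf (C)}, let $\Phi$ be harmonic, and put $\ve=n^{-1/2}$. For $Q\in C_0(N)$,
$$
\lim_{n\to\infty}\sup_{x\in G}\big|\E\big[Q(\Phi_\ve(x\xi_n))\big]-(e^{\LL}Q)(\Phi_\ve(x))\big|=0 .
$$
\end{pr}

\begin{proof}
Let $Pf(x)=\int f(xg)\,\mu(dg)$ and $Q\in C_c^\infty(N)$. For $k\in K$ put
$$
\LL_k=\int_G\Big\{\frac12\big(k\Phi(g)^{(1)}\big)_*^2+\big(k\Phi(g)^{(2)}\big)_*\Big\}\,\mu(dg),
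\qquad\text{so that}\quad\LL=\int_K\LL_k\,dk .
$$

\step{1} We show that, uniformly in $x\in G$,
\begin{equation}\label{gen}
\ve^{-2}(P-I)(Q\circ\Phi_\ve)(x)=(\LL_{\kappa(x)}Q)(\Phi_\ve(x))+o(1).
\end{equation}
Take $R$ so large that $\Phi_\ve(y)\notin\mathrm{supp}\,Q$ for $|y|>(R-1)/\ve$. If $|x|>R/\ve$, then both sides are $o(1)$, because $\mu(|g|>1/\ve)=o(\ve^2)$.

Now let $|x|\le R/\ve$. Put $a=\Phi_\ve(x)$, $\zeta=\kappa(x)\Phi(g)$ and $b=\tau_\ve\zeta$, so that $\Phi_\ve(xg)=a\cdot_\ve b$. Fix $\eta\in(0,1)$. The event $\|\zeta\|>\eta/\ve$ has probability $o(\ve^2)$. On its complement, Taylor's formula along the one-parameter subgroup $t\mapsto tb$ gives
$$
Q(a\cdot_\ve b)-Q(a)=\ve\,\zeta^{(1)}_\ve Q(a)+\ve^2\Big(\frac12\big(\zeta^{(1)}_\ve\big)^2+\zeta^{(2)}_\ve\Big)Q(a)+O\big(\eta\ve^2\|\zeta\|^2\big).
$$
Here $Z_\ve$ is the left invariant vector field of $(N,\cdot_\ve)$ given by $Z$. It converges to $Z_*$ locally uniformly with all derivatives. By (\ref{harmonic}) and {\bf (M)}, the integral of $\zeta^{(1)}$ over $\{\|\zeta\|\le\eta/\ve\}$ is $o(\ve)$. Letting $\ve\to0$ and then $\eta\to0$, we get (\ref{gen}).

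\step{2} Write $\LL_k-\LL=\sum_\alpha c_\alpha(k)D_\alpha$, where the $D_\alpha$ are left invariant differential operators and the $c_\alpha$ are matrix coefficients of $K$ with mean zero. The right translates of the $c_\alpha$ span a finite dimensional $K$-module without non-zero fixed vectors. Thus there are continuous functions $u_\alpha$ with $u_\alpha(k)-\int u_\alpha(k\kappa(g))\,\mu(dg)=c_\alpha(k)$. Put
$$
Q^\ve(x)=Q(\Phi_\ve(x))+\ve^2\sum_\alpha u_\alpha(\kappa(x))\,(D_\alpha Q)(\Phi_\ve(x)).
$$
By (\ref{QI}) and (\ref{approx}), $\int|D_\alpha Q(\Phi_\ve(xg))-D_\alpha Q(\Phi_\ve(x))|\,\mu(dg)\to0$ uniformly in $x$. Hence (\ref{gen}) yields
$$
Q^\ve-Q\circ\Phi_\ve\to0,\qquad\ve^{-2}(P-I)Q^\ve-(\LL Q)\circ\Phi_\ve\to0
$$
uniformly on $G$. As $C_c^\infty(N)$ is a core, these are the hypotheses of the Trotter--Kurtz theorem \cite[Chapter 1, Theorem 6.5]{EK}, whose conclusion is our assertion.
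\end{proof}

In particular, $\Phi_{n^{-1/2}}(w\xi_n)$ converges in law to $\HH(a)\,da$ for each $w\in G$, and
\begin{equation}\label{tight}
q(R):=\sup_{n\ge1}\Pb\big(|\xi_n|>R\sqrt n\big)\longrightarrow0\qquad(R\to\infty).
\end{equation}

\subsection{The energy}

For a probability measure $\varpi$ on $G$, let $\check\varpi$ be its image under inversion, and put $f\star\varpi(x)=\int f(xy^{-1})\,\varpi(dy)$. The map $f\mapsto f\star\varpi$ is a contraction of $L^2(G)$ with adjoint $f\mapsto f\star\check\varpi$. For real $f\in L^2(G)$ we set
$$
\ell_f(g)=\|f(\cdot\,g)-f\|_2 .
$$
This function is symmetric and subadditive on $G$. With $\nu=\sum_{k\ge1}2^{-k}\mu^k\star\check\mu^k$, we define the {\it energy} $\En(f)\geq 0$ by
$$
\En(f)^2=\frac12\int_G\ell_f(g)^2\,\nu(dg)=\sum_{k\ge1}2^{-k}\big(\|f\|_2^2-\|f\star\mu^k\|_2^2\big).
$$
The second expression telescopes, and we obtain
\begin{equation}\label{tele}
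\sum_{k\ge k_0}\En(f\star\mu^k)^2\le2\|f\star\mu^{k_0}\|_2^2 .
\end{equation}

\begin{lm}\label{cheap}
For every non-empty open set $O\subset G$ there is $C_O>0$ such that, for every $f$, some $g\in O$ satisfies $\ell_f(g)\le C_O\En(f)$.
\end{lm}

\begin{proof}
Let $L$ be the closed subgroup generated by $\mathrm{supp}\,\nu$, that is, by the sets $S^kS^{-k}$. We first show that $L=G$. For $g\in S$ we have $gLg^{-1}\subset L$. Comparing dimensions, we see that $g$ normalizes the identity component $L^0$. So $L^0$ is normal in $G$, and $L/L^0$ is discrete in $G/L^0$. Suppose that $h\in L\setminus gLg^{-1}$. Then the $2^k$ elements
$$
h^{e_0}\,(gh^{e_1}g^{-1})\cdots(g^{k-1}h^{e_{k-1}}g^{1-k})\in L\qquad(e_i\in\{0,1\})
$$
are distinct modulo $L^0$, since the class modulo $gLg^{-1}$ determines $e_0$, and so on. They lie in $B(Ck)$, which contradicts polynomial growth. Thus $S$ normalizes $L$, so $L$ is normal. As $S$ lies in one coset of $L$, {\bf (A)} gives $L=G$.

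The measure $\nu$ is symmetric. Hence there are open sets $O_1,\dots,O_k$ of positive $\nu$-measure with $O_1\cdots O_k\subset O$. Each $O_j$ contains a point where $\ell_f^2\le2\En(f)^2/\nu(O_j)$. We take the product of these points.
\end{proof}

The element $g$ depends on $f$, but the constant does not. All constants in Sections 3.4 and 4.1--4.3 are likewise independent of $f$.

\subsection{A covering group}

Let $\g=\g_1\supset\g_2\supset\cdots$ be the lower central series. Choose $s\ge1$ with $\g_{s+1}=\g_{s+2}=:\h$. Put $d_0=\dim W_0$, and take a basis $X_1,\dots,X_d$ of $\g$ such that the vectors $\chi(\exp X_i)$, $i\le d_0$, form a basis of $W_0$.

Let $\mathfrak f$ be the free nilpotent Lie algebra of step $s$ on $e_1,\dots,e_d$, and map it onto $\g/\h$ by $e_i\mapsto X_i+\h$. Let $\widetilde\g\subset\g\times\mathfrak f$ consist of the pairs whose entries have the same image in $\g/\h$. Denote by $\tG$ and $\F$ the simply connected groups with Lie algebras $\widetilde\g$ and $\mathfrak f$, and by
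$$
\varrho:\tG\longrightarrow G,\qquad\pi:\tG\longrightarrow\F
$$
the two surjections. By the spectral criterion, $\tG$ has polynomial growth, so Lemma \ref{geom} applies to it. We give $\tG$ a left invariant metric for which $\varrho$ is a Riemannian submersion. Then $|\varrho(z)|\le|z|$, and every $x\in G$ has a lift of length $|x|$.

The kernel $H$ of $\pi$ is connected, with Lie algebra $\h\times\{0\}$, which we identify with $\h$. Since $[\widetilde\g,\h]=\h$, the lower central series of $\tG$ consists of the closed connected subgroups
$$
\tG_i=\pi^{-1}(\F_i)\quad(1\le i\le s+1),\qquad\tG_{s+1}=H .
$$
We regard $\ell_f$ as a function on $\tG$ through $\varrho$, and we put
$$
\omega_i(f)=\sup\{\ell_f(z)\mid z\in\tG_i,\ |z|\le1\}.
$$

\begin{lm}\label{net}
Let $Y\subset\tG_i$ be compact, and let $U$ be a neighborhood of the unit in $\tG_i$. There is $C>0$ such that, for every $f$, each $y\in Y$ can be written as $\gamma u$ with $\gamma\in\tG_i$, $u\in U$ and $\ell_f(\gamma)\le C\En(f)$.
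\end{lm}

\begin{proof}
Since $\varrho$ is open, Lemma \ref{cheap} holds on $\tG$. Every element of $\tG_i$ is a finite product of $i$-fold commutators and their inverses. Perturbing the entries of these commutators keeps the product in $\tG_i$. Hence Lemma \ref{cheap} holds for open subsets of $\tG_i$. Now cover $Y$ by finitely many such sets $O$ with $O^{-1}O\subset U$.
\end{proof}

Fix small compact neighborhoods $O_i$ of $\exp(X_i,e_i)$ in $\tG$. Given $f$, choose $b_i\in O_i$ with $\ell_f(b_i)\le C\En(f)$. The elements $\exp e_i$ generate a lattice $\Lambda$ in $\F$, and $\Lambda\cap\F_i$ is cocompact in $\F_i$. By freeness, there is an automorphism $\alpha$ of $\F$ with $\alpha(\exp e_i)=\pi(b_i)$. It lies in a compact set independent of $f$. We define the closed subgroup
$$
\Gamma_f=\pi^{-1}(\alpha\Lambda)\supset H .
$$
There are compact sets $Y_i\subset\tG_i$, independent of $f$, such that
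\begin{equation}\label{cocompact}
\tG_i=(\Gamma_f\cap\tG_i)\,Y_i .
\end{equation}

\begin{lm}\label{chain}
We have
\begin{align}
\ell_f(z)&\le C(1+|z|)\En(f)+\omega_{s+1}(f)&&(z\in\Gamma_f),\label{chain1}\\
\ell_f(z)&\le C(1+|z|)\En(f)+C\omega_i(f)&&(z\in\tG_i,\ 1\le i\le s+1).\label{chain2}
\end{align}
\end{lm}

\begin{proof}
Let $Y\subset\tG$ be compact and $y\in Y\cap\Gamma_f$. Then $\alpha^{-1}\pi(y)$ lies in a fixed finite subset of $\Lambda$. So $y$ is a word of bounded length in the $b_i^{\pm1}$, times an element of a fixed compact subset of $H$. By Lemma \ref{net},
\begin{equation}\label{onestep}
y=\gamma v,\qquad\ell_f(\gamma)\le C_Y\En(f),\qquad v\in H\cap B(1).
\end{equation}
Let $z\in\Gamma_f$. Following a geodesic and using (\ref{cocompact}), we find $z_0=1,z_1,\dots,z_k=z$ in $\Gamma_f$ with $k\le|z|+1$ and $|z_{j-1}^{-1}z_j|\le C$. Put $v_0=1$, and use (\ref{onestep}) successively to write $v_{j-1}z_{j-1}^{-1}z_j=\gamma_jv_j$. Then $z=\gamma_1\cdots\gamma_kv_k$, which proves (\ref{chain1}). The set $Y_i$ lies in a fixed power of $\tG_i\cap B(1)$. Thus (\ref{chain2}) follows from (\ref{chain1}) and (\ref{cocompact}).
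\end{proof}

It is important that the terms $\omega_i(f)$ are not multiplied by $|z|$.

\section{Proof of main results}

We call $(f,f^\sharp)$ a {\it regular pair} if $f,f^\sharp\in L^2(G)$ and
$$
|f(wx)-f(x)|\le|w|\,f^\sharp(x)\qquad(x\in G,\ |w|\le1).
$$
For $\varphi\in C_c^\infty(G)$ there is a non-negative $\varphi^\sharp\in C_c^\infty(G)$ such that $(\varphi,\varphi^\sharp)$ is regular. Then $(\varphi\star\varpi,\varphi^\sharp\star\varpi)$ is regular for every probability measure $\varpi$. We also put $T_r(f)=\|f\mathbf 1_{G\setminus B(r)}\|_2$.

\subsection{The stable term of the lower central series}

\begin{lm}\label{SK}
For every $\sigma>0$ there is $C_\sigma>0$ with the following property. For every $f$, every $h\in H\cap B(1)$ and every $\eta\in(0,1)$, we can write $h=\gamma v$ with $\gamma,v\in H$, $|v|\le\eta$ and $\ell_f(\gamma)\le C_\sigma\eta^{-\sigma}\En(f)$.
\end{lm}

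\begin{proof}
Let $|\cdot|_H\ge|\cdot|$ be the length for the induced Riemannian metric of $H$. Since $[\widetilde\g,\h]=\h$, there are $E_1,\dots,E_k\in\widetilde\g$ such that every $Z\in\h$ equals $\sum_j[E_j,Z_j]$ with $Z_j\in\h$ and $|Z_j|\le|Z|/2$. Let $\theta>0$ be small. Denote by $\mathrm S(\delta,c)$ the statement that every $h\in H$ with $|h|_H\le\delta$ equals $\gamma v$ with $\gamma\in H$, $\ell_f(\gamma)\le c\En(f)$ and $|v|_H\le\theta\delta$.

Assume $\mathrm S(\delta,c)$ for some $\delta\le\theta^3$. Let $\theta^2\le t\le\theta$ and $|h|_H\le t\delta$. Then $\log h=t\sum_j[E_j,Z_j]$ with $|Z_j|\le\delta$. By assumption, there are $\gamma_j=\exp Z_j'\in H$ with $|Z_j'-Z_j|\le C\theta\delta$ and $\ell_f(\gamma_j)\le c\En(f)$. By Lemma \ref{net}, there are $y_j=\exp(tE_j+O(t^2))$ with $\ell_f(y_j)\le C_t\En(f)$. The element $\gamma=\prod_jy_j\gamma_jy_j^{-1}\gamma_j^{-1}$ of $H$ satisfies
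$$
\log\gamma=\sum_j(\Ad y_j-I)Z_j'+O(\delta^2)=\log h+O(t\theta\delta).
$$
Therefore
$$
|\gamma^{-1}h|_H\le C_0t\theta\delta,\qquad\ell_f(\gamma)\le(2kc+2kC_t)\En(f),
$$
where $C_0\ge1$ does not depend on $\theta$. Suppose that $\theta\le C_0^{-2}$. We apply this with $t=\theta$, and then to the remainder with $t=C_0\theta^2$. The final remainder has length at most $C_0^2\theta^3\delta\le\theta^2\delta$. Thus $\mathrm S(\delta,c)$ implies $\mathrm S(\theta\delta,4kc+C_\theta)$.

Lemma \ref{net} gives $\mathrm S(\theta^3,C_\theta)$. By induction, $\mathrm S(\theta^{3+j},C_\theta(5k)^j)$ holds for all $j\ge0$. Given $h\in H\cap B(1)$, we use Lemma \ref{net} once and then these statements in turn. We obtain $h=\gamma v$ with $|v|_H\le\theta^{3+j}$ and $\ell_f(\gamma)\le C_\theta'(5k)^j\En(f)$. It remains to choose $\theta$ with $5k\le\theta^{-\sigma}$.
\end{proof}

\begin{lm}\label{bottom}
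For every $\sigma>0$, all sufficiently large $r$ and all regular pairs,
$$
\omega_{s+1}(f)\le C_\sigma r^\sigma\En(f)+Cr^{-1}\|f^\sharp\|_2+2T_r(f).
$$
\end{lm}

\begin{proof}
By Lemma \ref{SK} with $\eta=r^{-d-1}$, it suffices to bound $\ell_f(v)$ for $v\in G$ with $|v|\le r^{-d-1}$. If $|x|\le r+1$, then $|xvx^{-1}|\le C/r$ by (\ref{Ad}), so $|f(xv)-f(x)|\le Cr^{-1}f^\sharp(x)$. If $|x|>r+1$, then $x$ and $xv$ are both outside $B(r)$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

The group $\tG$ acts on $N$ through $\varrho$. The next lemma says that the orbits of $\Gamma_f$ grow like $r^D$, uniformly in the base point.

\begin{lm}\label{orbit}
Suppose that the neighborhoods $O_i$ are small enough. For every $c>0$ there is $C>0$ such that, for every $f$ and every integer $r\ge2$, there are $r^D$ elements $\gamma\in\Gamma_f\cap B(Cr)$ for which the points $\gamma[p]$ are at mutual $d_N$-distance greater than $c$, for every $p\in N$.
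\end{lm}

\begin{proof}
\step{1} Let $\widehat\g$ and $\fk$ be the Lie algebras of $\hG$ and $K$. Let $\g'$ and $\h'$ be the images of $\g$ and $\h$ in $\widehat\g$. We show that $\h'$ is an ideal of $\widehat\g$ containing $[\fk,\fk]$ and $[\fk,\n]$.

The group $\hG$ is real algebraic. Let $L$ be the Zariski closure of $\iota(G)$. Its projection to $K$ is closed and dense, hence equals $K$. So $L\cap N$ is cocompact in $L$, and therefore in $N$. Being Zariski closed, it equals $N$. Thus $L=\hG$.

It follows that $\Ad\hG$ preserves every term $\g_i'$ of the lower central series of $\g'$. It acts trivially on $\widehat\g/\g'$ and on $\g_i'/\g_{i+1}'$, because $\iota(G)$ does. Hence $\widehat\g/\h'$ is nilpotent. The claim follows, since $[\fk,\fk]$ is perfect and $[\fk,[\fk,\n]]=[\fk,\n]$.

\step{2} Let $Z$ be the identity component of the center of $K$, and let $N^K$ be the group of $K$-fixed points in $N$. By Step 1, $\h'$ and the Lie algebra of $N^K\times Z$ span $\widehat\g$. So the product map $H\times(N^K\times Z)\to\hG$ is an open surjection. Multiplying $b_i$ by an element of a fixed compact subset of $H$, we find
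$$
a_it_i\in\iota\varrho\big(\Gamma_f\cap B(C)\big),\qquad a_i\in N^K,\quad t_i\in Z\qquad(1\le i\le d_0).
$$
Here $a_i^{(1)}=\chi(\varrho(b_i))$ is close to $\chi(\exp X_i)$. For $d_0<i\le d_1$, put $t_i=1$ and let the $a_i$ form a fixed basis of $W_1\subset[\fk,\n]$. For these $i$ and all $t\in Z$, the elements $(ta_i)^{\pm1}\in N$ lie in $\iota\varrho(H\cap B(C))$.

Let $w$ be a word of length $l$ in letters $x_1^{\pm1},\dots,x_{d_1}^{\pm1}$. Denote by $w(a)\in N$ and $w(t)\in Z$ its values at $(a_i)$ and $(t_i)$. Then
\begin{equation}\label{word}
w(a)w(t)\in\iota\varrho\big(\Gamma_f\cap B(Cl)\big).
\end{equation}
Indeed, to append $x_i^{\pm1}$ we multiply on the right by $(a_it_i)^{\pm1}$ if $i\le d_0$, and by $(w(t)^{-1}a_i)^{\pm1}\in N$ if $i>d_0$.

\step{3} For each $j$, choose a set $\mathcal I_j$ of $d_j$ multi-indices $I=(i_1,\dots,i_j)$ such that the iterated brackets $a_I$ of $a_{i_1}^{(1)},\dots,a_{i_j}^{(1)}$ form a basis of $\n_j/\n_{j+1}$. If the $O_i$ are small, these sets can be chosen independently of $f$, and the bases range over a compact set of bases.

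Fix a large integer $M$. Let $I\in\mathcal I_j$, and let $k=\sum_{l<j}k_lr^l$ with digits $0\le k_l<r$. Define $w_{I,k}$ as the product over $l$ of the iterated commutators of
$$
x_{i_1}^{Mk_l},\ x_{i_2}^r,\ \dots,\ x_{i_{l+1}}^r,\ x_{i_{l+2}},\ \dots,\ x_{i_j}.
$$
This word has length at most $CMr$. Its value $w_{I,k}(a)$ lies in $\n_j$ and is congruent to $Mk\,a_I$ modulo $\n_{j+1}$. There are $r^D$ families $(k_I)$ with $0\le k_I<r^j$ for $I\in\mathcal I_j$, $1\le j\le J$. For each family put $w_j=\prod_{I\in\mathcal I_j}w_{I,k_I}$ and $w=w_J\cdots w_1$, and take $\gamma$ as in (\ref{word}). Since $Z$ is abelian, $w(t)=w_1(t)$.

Let $\gamma,\gamma'$ come from two families which first differ in layer $j$. If $j\ge2$, then $\gamma[p]^{-1}\cdot\gamma'[p]$ lies in $\n_j$ and is congruent to $M\sum_I(k_I'-k_I)a_I$ modulo $\n_{j+1}$. If $j=1$, its $W_0$-component is $M\sum_{i\le d_0}(k_i'-k_i)a_i^{(1)}$. Should this vanish, then $w(t)=w'(t)$, and the $W_1$-component is $M\sum_{i>d_0}(k_i'-k_i)a_i$. In every case $\gamma[p]^{-1}\cdot\gamma'[p]$ has Euclidean norm at least $M/C$. For large $M$ this gives $d_N(\gamma[p],\gamma'[p])>c$.
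\end{proof}

From now on the $O_i$ are fixed as in this lemma. We deduce an inequality of Nash type.

\begin{lm}\label{nash}
Let $0\le\varphi\in C_c^\infty(G)$. For every probability measure $\varpi$ and every $r\ge1$, the function $f=\varphi\star\varpi$ satisfies
$$
\|f\|_2\le Cr\En(f)+\omega_{s+1}(f)+Cr^{-D/2}.
$$
\end{lm}

\begin{proof}
We may assume that $r\ge2$ is an integer. Let $\lambda$ be the normalized restriction to $B(r)$ of a left Haar measure of $\Gamma_f$, and put $\bar f(x)=\int f(x\varrho(\gamma))\,\lambda(d\gamma)$. By (\ref{chain1}), $\|f-\bar f\|_2\le Cr\En(f)+\omega_{s+1}(f)$. Since $\|\bar f\|_1=\|\varphi\|_1$, it suffices to show that $\bar f\le Cr^{-D}$.

Fix $x,y\in G$ and put $p=x^{-1}[0]$, $p'=y^{-1}[0]$. If $\gamma\in\Gamma_f\cap B(r)$ and $\varphi(x\varrho(\gamma)y^{-1})\ne0$, then $\gamma$ belongs to
$$
A=\{\gamma\in\Gamma_f\cap B(r)\mid d_N(\gamma[p'],p)\le c\},
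$$
where $c$ depends only on $\varphi$. Apply Lemma \ref{orbit} with $2c$. The resulting $r^D$ left translates of $A$ are disjoint and lie in $\Gamma_f\cap B(Cr)$. Lemma \ref{geom} (3) gives $\lambda(A)\le Cr^{-D}$. Integrating in $y$ with respect to $\varpi$ completes the proof.
\end{proof}

\begin{pr}\label{L2bound}
Assume {\bf (M)}. For $0\le\varphi\in C_c^\infty(G)$ and $b\ge1$, we have
$$
\|\varphi\star\delta_y\star\mu^n\|_2\le Cn^{-D/4}\qquad(n\ge1,\ |y|\le n^b).
$$
\end{pr}

\begin{proof}
Let $n$ be large, and put $f_k=\varphi\star\delta_y\star\mu^k$ for $k\le n$. By {\bf (M)},
\begin{equation}\label{crude}
\Pb(|\xi_k|>t)\le Cn^2t^{-2}\qquad(k\le n).
\end{equation}
With $R=n^{b+D+2}$, this gives $T_R(f_k)\le Cn^{-D}$. We apply Lemma \ref{bottom} with radius $R$ and with $\sigma$ so small that $R^\sigma\le n^{1/8}$. Together with Lemma \ref{nash}, it yields
$$
\|f_k\|_2\le C_1r\En(f_k)+Cr^{-D/2}\qquad(k\le n,\ n^{1/8}\le r\le n).
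$$
Let $\sqrt n\le k\le n/2$. By (\ref{tele}), some $k'\in[k,2k)$ satisfies $\En(f_{k'})^2\le2\|f_k\|_2^2/k$. Take $r=c\sqrt k$ with $\sqrt2\,C_1c=2^{-D}$. Since $\|f_k\|_2$ is non-increasing in $k$, we get
$$
\|f_{2k}\|_2\le2^{-D}\|f_k\|_2+Ck^{-D/4}.
$$
In terms of $A_k=k^{D/4}\|f_k\|_2$, this reads $A_{2k}\le2^{-3D/4}A_k+C$. We start from $k=\lceil\sqrt n\,\rceil$, where $A_k\le Cn^{D/8}$, and double $k$ until it lies in $(n/2,n]$. This takes at least $\frac12\log_2n-2$ steps, so at the end $A_k\le C$. The claim follows by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $n$ be large. If one of $|x|,|y|$ exceeds $n^{b+D+2}$, the bound follows from (\ref{crude}). Otherwise, take $0\le\psi\in C_c^\infty(G)$ equal to $1$ on $B(c+1)$, and put $m=[n/2]$. Then
$$
\Pb\big(x\xi_ny^{-1}\in B(c)\big)\le C\,\E\int_G\psi(w)\psi(wx\xi_ny^{-1})\,dw
=C\big\langle\psi\star\delta_x\star\mu^{n-m},\ \psi\star\delta_y\star\check\mu^m\big\rangle .
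$$
Both $\mu$ and $\check\mu$ satisfy {\bf (A)} and {\bf (M)}. We conclude by the Schwarz inequality and Proposition \ref{L2bound}.
\end{proof}

\subsection{A Poincar\'e inequality at the unit scale}

The following estimate is the heart of the proof. It turns regularity on the left into regularity on the right, at a cost that is negligible on the scale $r$.

\begin{pr}\label{poincare}
There is $C>0$ such that, for every $\delta\in(0,1)$, all $r\ge r_0(\delta)$ and all regular pairs,
$$
\omega_1(f)\le C\big\{\delta r\En(f)+\delta\|f^\sharp\|_2+T_r(f)\big\}.
$$
\end{pr}

\begin{proof}
We prove this bound for $\omega_i(f)$ by downward induction on $i$. The case $i=s+1$ is Lemma \ref{bottom} with $\sigma=1/2$.

Let $i\le s$. Take a symmetric neighborhood $U\subset B(\delta)$ of the unit in $\tG$ as in Lemma \ref{geom} (2), and let $u\in U\cap\tG_i$. For $x\in G$ and $z\in\tG$ we abbreviate $x\varrho(z)$ to $xz$, and similarly on the left. The map $Ax=u^{-1}xu$ preserves the Haar measure of $G$. By regularity,
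\begin{equation}\label{p1}
\ell_f(u)\le\delta\|f^\sharp\|_2+\|f\circ A-f\|_2 .
\end{equation}
Let $|x|\le r+2$, and let $\tilde x$ be a lift of $x$ of the same length. Then $Ax=xz$ with $z=\tilde x^{-1}u^{-1}\tilde xu\in\tG_{i+1}$. For large $r$ we have $|z|\le\rho:=2\delta r$ and $\rho\geq 1$.

The element $z$ depends on $x$, and we remove this dependence by averaging. Put $D_\rho=\tG_{i+1}\cap B(\rho)$, and let $m'$ be a left Haar measure of $\tG_{i+1}$. For $y\in D_\rho$ we have $xy=(Ax)(z^{-1}y)$ and $z^{-1}y\in D_{2\rho}$. Hence
$$
|f(Ax)-f(x)|^2\le\frac{2}{m'(D_\rho)}\int_{D_{2\rho}}\Big\{|f(xy)-f(x)|^2+|f((Ax)y)-f(Ax)|^2\Big\}\,m'(dy).
$$
We integrate over $B(r+2)$ and use Lemma \ref{geom} (3). If $|x|>r+2$, then $x$ and $Ax$ are both outside $B(r)$. In view of (\ref{chain2}), we obtain
\begin{equation}\label{p2}
\|f\circ A-f\|_2\le C\sup_{D_{2\rho}}\ell_f+2T_r(f)\le C\delta r\En(f)+C\omega_{i+1}(f)+2T_r(f),
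\end{equation}
with $C$ independent of $\delta$.

By Lemma \ref{net}, every element of $\tG_i\cap B(1)$ equals $\gamma u$ with $u\in U\cap\tG_i$ and $\ell_f(\gamma)\le C_\delta\En(f)$. For large $r$ we have $C_\delta\le\delta r$. Thus (\ref{p1}) and (\ref{p2}) complete the induction.
\end{proof}

\subsection{Proof of Theorem \ref{LLT}}

We now assume {\bf (M)} and {\bf (C)}, and take $\Phi$ harmonic. Fix $0\le\varphi\in C_c^\infty(G)$ with integral one, and put $f_n=\varphi\star\mu^n$ and $f_n^\sharp=\varphi^\sharp\star\mu^n$. Thus $f_n$ is the density of $w\xi_n$, where $w$ is independent of the walk and has density $\varphi$. Proposition \ref{L2bound}, Theorem \ref{upper} and (\ref{tight}) give, for each large $R$ and all large $n$,
\begin{equation}\label{bounds}
\|f_n\|_2+\|f_n^\sharp\|_2\le Cn^{-D/4},\quad\|f_n\|_\infty\le Cn^{-D/2},\quad
T_{R\sqrt n}(f_n)^2\le Cq(R/2)\,n^{-D/2}.
\end{equation}
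We first prove the LLT in $L^2$.

\begin{lm}\label{L2LLT}
For $Q\in C_c(N)$ and $\ve=n^{-1/2}$,
$$
\limsup_{n\to\infty}\ \ve^{-D/2}\big\|f_n-\ve^DQ\circ\Phi_\ve\big\|_2\le\|\HH-Q\|_{L^2(N)} .
$$
\end{lm}

\begin{proof}
Expand the square of the left-hand side. By Proposition \ref{CLT} and (\ref{haar}), the terms involving $Q$ converge to $-2\int Q\HH+\int Q^2$. So it suffices to prove
\begin{equation}\label{norm}
\limsup_{n\to\infty}n^{D/2}\|f_n\|_2^2\le\int_N\HH^2\,da .
\end{equation}

\step{1} Fix $\theta\in(0,1/2)$. By (\ref{tele}) and (\ref{bounds}), for large $n$ there is $m=m(n)\in[(1-\theta)n,n]$ with $\En(f_m)\le C_\theta m^{-1/2-D/4}$. In the rest of this proof we put $\ve=m^{-1/2}$. Proposition \ref{poincare} with $r=R/\ve$ gives
$$
\limsup_{n\to\infty}\ve^{-D/2}\omega_1(f_m)\le C_\theta\,\delta R+C\delta+Cq(R/2)^{1/2}.
$$
Letting $\delta\to0$ and then $R\to\infty$, we get $\omega_1(f_m)=o(\ve^{D/2})$. By (\ref{chain2}) with $i=1$, for every $\eta>0$,
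\begin{equation}\label{equi}
\limsup_{n\to\infty}\ \ve^{-D/2}\sup_{|g|\le\eta/\ve}\ell_{f_m}(g)\le C_\theta\,\eta .
\end{equation}

\step{2} The function $u=\ve^{-D}f_m$ is a probability density for the measure $d_\ve x=\ve^Ddx$. It is bounded uniformly in $n$, by (\ref{bounds}). Take $\Xi,\zeta\in C_c(N)$ such that $0\le\Xi\le1$, $0\le\zeta\le C\eta^{-D}$, $\int\zeta=1$, and $\zeta$ is supported in $\{\|a\|\le\eta\}$. Put
$$
k(x,y)=\Xi(\Phi_\ve(x))\,\zeta\big(\Phi_\ve(x)^{-1}*\Phi_\ve(y)\big).
$$
By (\ref{haar}) and equicontinuity, $\int k(x,y)\,d_\ve y=\Xi(\Phi_\ve(x))+o(1)$ uniformly in $x$. Therefore
\begin{align*}
\int\Xi(\Phi_\ve(x))u(x)^2\,d_\ve x&=\iint k(x,y)u(x)u(y)\,d_\ve x\,d_\ve y\\
&\quad+\iint k(x,y)u(x)\big(u(x)-u(y)\big)\,d_\ve x\,d_\ve y+o(1).
\end{align*}
By Proposition \ref{CLT}, the first term on the right converges to
$$
\iint\Xi(a)\zeta(a^{-1}*b)\HH(a)\HH(b)\,da\,db\le\int\HH^2\,da .
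$$
For large $n$, (\ref{QI}) and (\ref{approx}) show that $k(x,y)\ne0$ implies $|x^{-1}y|\le C\eta/\ve$. The ball of this radius has $d_\ve$-measure at most $C\eta^D$. By the Schwarz inequality and (\ref{equi}), the second term is at most
$$
C\ve^{-D/2}\sup_{|g|\le C\eta/\ve}\ell_{f_m}(g)\le C_\theta\,\eta+o(1).
$$
Finally, since $u$ is bounded,
$$
\limsup_{n\to\infty}\int\big(1-\Xi(\Phi_\ve(x))\big)u(x)^2\,d_\ve x\le C\int(1-\Xi)\HH\,da .
$$
Letting $\eta\to0$ and then $\Xi\nearrow1$, we obtain $\limsup m^{D/2}\|f_m\|_2^2\le\int\HH^2$. Since $\|f_n\|_2\le\|f_m\|_2$ and $\theta$ is arbitrary, (\ref{norm}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LLT}]
\step{1} We first reduce (\ref{main}). Every $F\in C_c(G)$ is a uniform limit, with supports in a fixed compact set, of linear combinations of functions
$$
F(g)=\int_G\varphi(w)\psi(wg)\,dw,
$$
where $\varphi,\psi\in C_c^\infty(G)$ are non-negative with integral one. By Theorem \ref{upper}, it suffices to treat such an $F$. Note that $\int F=1$. For $|x|>n^{D+2}$, both terms in (\ref{main}) tend to zero uniformly, by (\ref{crude}) and (\ref{QI}). So we assume $|x|\le n^{D+2}$.

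\step{2} Fix $\theta\in(0,1/2)$, and put $m=[\theta n]$ and $\ve=(n-m)^{-1/2}$. We have
$$
\E\big[F(\xi_nx^{-1})\big]=\big\langle f_{n-m},\ \psi\star\delta_x\star\check\mu^m\big\rangle .
$$
The second factor is the density of $vx\xi_m^{-1}$, where $v$ is independent of the walk and has density $\psi$. Its $L^2$-norm is at most $C_\theta n^{-D/4}$, by Proposition \ref{L2bound}. We apply Lemma \ref{L2LLT} with functions $Q$ that approximate $\HH$ both uniformly and in $L^2(N)$. This gives, uniformly in $x$,
\begin{equation}\label{last}
\ve^{-D}\,\E\big[F(\xi_nx^{-1})\big]=\E\big[\HH\big(\Phi_\ve(vx\xi_m^{-1})\big)\big]+o(1).
\end{equation}

With probability at least $1-q(\theta^{-1/4})$, we have $|\xi_m|\le\theta^{1/4}\sqrt n$. On this event, the quantity
$$
\sup_{x\in G}\big|\HH\big(\Phi_\ve(vx\xi_m^{-1})\big)-\HH\big(\Phi_{n^{-1/2}}(x)\big)\big|
$$
tends to zero uniformly as $n\to\infty$ and then $\theta\to0$. For $|x|\le R\sqrt n$ this follows from (\ref{approx}), because $\HH$ is continuous and $K$-invariant. For $|x|>R\sqrt n$ with $R$ large, both values are small by (\ref{QI}). Since $\ve^{-D}n^{-D/2}\to(1-\theta)^{D/2}$, letting $\theta\to0$ in (\ref{last}) proves (\ref{main}).

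\step{3} The measure $\check\mu$ also satisfies {\bf (A)}, {\bf (M)} and {\bf (C)}. Let $\check\Phi$ be a harmonic realization for it, obtained from $\Phi$ by conjugation, and let $\check\HH$ be the corresponding density. Put $\ve=n^{-1/2}$. For $|x|\le R/\ve$ we have $\check\Phi_\ve(x)=\Phi_\ve(x)+O_R(\ve)$, and so
$$
\check\Phi_\ve(x^{-1})=\kappa(x)^{-1}\Phi_\ve(x)^{-1}+O_R(\ve).
$$
Take $x=\xi_n$, and test the CLTs for $\mu$ and $\check\mu$ against $K$-invariant functions. As both densities are $K$-invariant, we find $\check\HH(a)=\HH(a^{-1})$. Hence $\check\HH(\check\Phi_\ve(x^{-1}))-\HH(\Phi_\ve(x))\to0$ uniformly in $x\in G$. The assertion for $F(x^{-1}\xi_n)$ is now (\ref{main}) applied to $\check\mu$, to the function $g\mapsto F(g^{-1})$ and to the point $x^{-1}$. The last assertion of the theorem is the case $x=1$.
\end{proof}

\section{Examples}

\subsection{The Euclidean motion group}

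Let $G=\R^m\rtimes SO(m)$ with $m\ge3$. This group is perfect. So {\bf (C)} is automatic, and {\bf (A)} only says that $S$ generates a dense subgroup. Under {\bf (M)}, there is a unique point $o\in\R^m$ with $\E\,g_1[o]=o$. The harmonic realization is $g\mapsto g[o]-o$, and $\Sigma=\sigma^2I$ with $\sigma^2=m^{-1}\E|g_1[o]-o|^2$. For $Q\in C_c(\R^m)$, Theorem \ref{LLT} gives
$$
n^{m/2}\,\E\big[Q(\xi_n[0]-y)\big]=(2\pi\sigma^2)^{-m/2}e^{-|y|^2/(2\sigma^2n)}\int_{\R^m}Q+o(1),
$$
uniformly in $y\in\R^m$. This is the leading term of the LLT in \cite{Var}, here under a second moment.

\subsection{The Heisenberg motion group}

Let $N=\mathbb C\times\R$ with the product $(z,t)(z',t')=(z+z',\,t+t'+\frac12\mathrm{Im}(\bar zz'))$. Let $G=N\rtimes U(1)$, where $U(1)$ rotates $z$. Then $D=4$, and {\bf (C)} is again automatic. Assume {\bf (A)} and {\bf (M)}, and write $g_1=(z,t,e^{i\theta})$. The harmonic realization is obtained by conjugating with $(w,0)$, where $w=\E z/(1-\E e^{i\theta})$. We find $\Sigma=\sigma^2I$ and
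$$
\sigma^2=\frac12\E\big|z+(e^{i\theta}-1)w\big|^2,\qquad
\beta=\E\Big[t+\frac12\mathrm{Im}\big((\bar z-\bar w)e^{i\theta}w-\bar wz\big)\Big].
$$
The function $\HH$ is the density of $(\sigma B_1,\sigma^2A_1+\beta)$, where $B$ is a planar Brownian motion and $A$ is its L\'evy area. By L\'evy's formula, the density of $A_1$ given $B_1=0$ is $\frac\pi2\cosh^{-2}(\pi a)$. Therefore
$$
n^2\mu^n\longrightarrow\frac{1}{4\sigma^4\cosh^2(\pi\beta/\sigma^2)}\,dz\,dt\,\frac{d\theta}{2\pi}\qquad\text{vaguely.}
$$
The drift $\beta$ need not vanish even if $t=0$ almost surely. Thus the second-layer drift of \cite{IKN} appears in the constant of the LLT.

\end{document}
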